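# Tensor product saturation in types $E_6$ and $E_7$ with one regular weight

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $G$ be a simple complex group of adjoint type, with root lattice $Q$. Let $\lambda_1,\lambda_2,\lambda_3$ be dominant weights with sum in $Q$. They define an ample $G$-linearized line bundle $L$ on a product of flag varieties:
$$X=G/P_1\times G/P_2\times G/P_3,\qquad \Gamma(X,L)=(V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3})^*.$$

The dependence of $X^{\rm ss}(L)$ on $L$ is described by the $G$-ample cone of Dolgachev and Hu [DH] and the GIT-fan of Ressayre [Re]. These decide whether *some power* of $L$ has an invariant section. The saturation problem asks whether $L$ itself then has one. Kapovich and Millson [KM1] conjectured that it does whenever $G$ is simply laced.

Knutson and Tao [KT] proved this in type $A$. Type $D_4$ is treated in [KKM], types $D_5$ and $D_6$ in [Ki], and all types $D_n$ in the recent preprint [OA]. For $E_6$ and $E_7$, the general theorem of [KM2] gives invariant sections of $L^{\otimes 36}$ and $L^{\otimes 144}$. We remove these exponents as soon as one of the three weights is regular.

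**Theorem.** *Let $G$ be of type $E_6$ or $E_7$. Let $\lambda_1,\lambda_2,\lambda_3$ be dominant weights with sum in $Q$, one of which is regular. If $V_{N\lambda_1}\otimes V_{N\lambda_2}\otimes V_{N\lambda_3}$ has a nonzero invariant for some $N>0$, then so does $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$.*

Thus, for $\mu$ regular and $\lambda$ arbitrary, the highest weights of $V_\lambda\otimes V_\mu$ are exactly the points of $\lambda+\mu+Q$ in the moment polytope. This is not the whole conjecture: we treat neither type $E_8$ nor triples of singular weights.

In Section 1 we attach to each point of $X$ a bundle with connection on $\mathbb P^1$, and show that invariants exist exactly when the general bundle is trivial. Section 2 deduces that, in a counterexample, semistable points have small cyclic stabilizers. In Sections 3 and 4 we deform the connection to exclude the orders three and four. Section 5 treats order two with Littelmann paths.

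That last section follows the plan of [OA]: maximize a functional on folded paths, add one fold, and slide. Folded paths of this kind go back to [KM2]. What we add is a length count which keeps the path of Lakshmibai–Seshadri (LS) type.

## 1. The bundle of a triple of flags

### 1.1 Definition

Let $G$ be simply laced of rank $r$, with Lie algebra $\mathfrak g$, maximal torus $T$ and roots $\Phi$ of squared length $2$. We identify weights with one-parameter subgroups of $T$, so that $P_i=P(\lambda_i)$.

Fix $D=p_1+p_2+p_3\subset\mathbb P^1$ and local coordinates $z_i$ at $p_i$. Let $K$ be the canonical bundle, so that $K(D)=\mathcal O(1)$. A point $x=(g_iP_i)$ of $X$ defines a $G$-bundle $E_x$. For a $G$-module $V$, the sections of $E_x(V)$ are the $V$-valued functions which are regular off $D$ and lie in $g_iz_i^{-\lambda_i}V[[z_i]]$ at $p_i$.

Differentiation defines a logarithmic connection $\nabla$ on $E_x$ with trivial monodromy. Its residue $R_i$ at $p_i$ is conjugate to $-\lambda_i$. By Grothendieck's theorem, $E_x$ is induced from $\mathcal O(1)$ by a one-parameter subgroup, its *type*. The type is congruent to $\sum\lambda_i$ modulo the coroot lattice. All this makes sense for any connected reductive group.

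### 1.2 Triviality and invariants

**Proposition 1.** *We have $\Gamma(X,L)^G\neq0$ if and only if $E_x$ is trivial for some $x$, or equivalently for general $x$.*

**Proof.** Write the weights as $\lambda,\mu,\nu^*$ and place them at $0,1,\infty$. Set $\gamma=\nu-\mu$ and $\mu_j=\langle\mu,\alpha_j\rangle$. Triviality is open and $G$-invariant, so we may assume that the last two flags are given by $\mu$ and $-\nu$. Then $E_x$ is trivial if and only if
$$(1-z)^\mu g\,z^{-\lambda}\in z^{-\gamma}G[z^{-1}]\,G[[z]].$$

Embed the relevant component of the affine Grassmannian in the projective space of its level one module. The point $z^{-\lambda}$ corresponds to an extremal vector $v_\lambda$. It generates a Demazure module $\mathcal D$ over $\mathfrak g[z]$, whose degree zero part is $V_\lambda$. The condition above says that $(1-z)^\mu gv_\lambda$ has a nonzero coordinate on the extremal line of weight $\gamma$. This line is the part of $\mathcal D$ of weight $\gamma$ and degree $d=(|\lambda|^2-|\gamma|^2)/2$. (If $\gamma$ is not a weight of $V_\lambda$, both assertions of the proposition fail.)

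Let $\mathfrak L$ be the variety of submodules $M$, of dimension vector $\lambda-\gamma$, in the injective module $I$ with socle of dimension vector $(\langle\lambda,\alpha_j\rangle)_j$ over the preprojective algebra. We use the following known facts.

- $\mathfrak L$ is Nakajima's Lagrangian variety, of pure dimension $d$. Its components $Z$ form the weight $\gamma$ part of the crystal of $V_\lambda$, and $\varepsilon_j(Z)$ is the dimension of the $j$-top of a general $M\in Z$ ([Na], [Sa], [ST]). So the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$ is the number of $Z$ with $\varepsilon_j(Z)\le\mu_j$ for all $j$.
- The weight $\gamma$ part of $\mathcal D$ is $H_*(\mathfrak L)$, with $H_{2d-2k}$ in degree $k$ ([FL], [KN]). After rescaling $z$, the element $h\otimes z^k$, $k\ge1$, acts by $-\sum_j\langle h,\alpha_j\rangle\,k!\,{\rm ch}_k(M_j)$, where the $M_j$ are the tautological bundles ([Va]).

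Since $(1-z)^\mu=\exp(-\sum_k\mu\otimes z^k/k)$, the coordinate of $(1-z)^\mu[Z]$ is proportional to the top Segre number of $\mathcal S=\bigoplus_jM_j^{\oplus\mu_j}$ on $Z$. Now $\mathcal S$ is a subbundle of a trivial bundle. So this number is nonzero if and only if the map $\mathcal S|_Z\to\bigoplus_j I_j^{\oplus\mu_j}$ is generically finite.

If $\varepsilon_j(Z)\le\mu_j$ for all $j$, a general point of $\mathcal S|_Z$ is a system of generators of $M$. The map is then generically injective.

Suppose instead that $\varepsilon=\varepsilon_j(Z)>\mu_j$. Varying only $M_j$ gives a Grassmannian ${\rm Gr}(\varepsilon,\varepsilon+\varphi)$ in $Z$ through a general $M$, where $\varphi=\varepsilon+\langle\gamma,\alpha_j\rangle>0$. The subspaces containing $\mu_j$ given vectors form a family of positive dimension, so the map is not generically finite.

The vectors $gv_\lambda$ span $V_\lambda$, and the proposition follows. ∎

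## 2. The stabilizers of semistable points

From now on we fix a counterexample to the theorem. Thus $\lambda_3$ is regular, $X^{\rm ss}(L)\ne\emptyset$, and no $E_x$ is trivial. We treat $E_6$ before $E_7$. By [KT], [KKM] and [Ki], we may therefore assume the statement of the theorem for every proper root subsystem of $\Phi$.

Let $H\supset T$ be a connected reductive subgroup, with roots $\Phi_H$ and root lattice $Q_H$. The $H^3$-orbit of a $T$-fixed point of $X$ is a product $X_H$ of flag varieties of $H$. It is associated with Weyl conjugates $w_i\lambda_i$ of our weights. We call $\sum w_i\lambda_i\in Q/Q_H$ its *class*.

The moment map of $G$ restricts on $X_H$ to that of $H$. So $X_H$ has an $H$-semistable point if and only if it meets $X^{\rm ss}(L)$. In that case $\sum w_i\lambda_i\in\mathbb Q\Phi_H$.

**Proposition 2.** *Every semistable point is stable and has a cyclic stabilizer. Let $s\neq1$ fix such a point. Then the order $m$ of $s$ and the type of $H=Z_G(s)^\circ$ are given by the table below, and the class of the corresponding $X_H$ generates $Q/Q_H\simeq\mathbb Z/m$.*

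| | $m=2$ | $m=3$ | $m=4$ |
|---|---|---|---|
| $E_6$ | $A_5A_1$ | $A_2A_2A_2$ | |
| $E_7$ | $D_6A_1$, $A_7$ | $A_5A_2$ | $A_3A_3A_1$ |

**Proof.** Let $H\neq G$ be such that $X_H$ meets $X^{\rm ss}(L)$, and suppose that the class is zero. Apply saturation and Proposition 1 to the simple factors of $H$. For general $x\in X_H$, the type of the $H$-bundle $E_x$ is then central and lies in $Q_H$. So it is zero, a contradiction.

The class is therefore nonzero. In particular $H$ is not a Levi subgroup, since for these $Q\cap\mathbb Q\Phi_H=Q_H$.

Now let $s\in T\setminus\{1\}$ fix a semistable point, and let $H=Z_G(s)^\circ$. The components of $X^s$ are of the form $X_H$. So $H$ lies in no proper Levi subgroup, that is, $H$ is semisimple. Hence no semistable point is fixed by a nontrivial torus, and $X^{\rm ss}(L)=X^{\rm s}(L)$.

The table is that of Borel and de Siebenthal, and $\langle s\rangle$ is dual to $Q/Q_H$. As the class is nonzero, $s$ acts nontrivially on the fiber of $L$. So each stabilizer acts faithfully on that fiber, which gives the remaining assertions. ∎

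## 3. Deformations with trivial monodromy

### 3.1 Leading terms

**Lemma 1.** *Let $\nabla+t\phi+t'\psi$, for $t,t'\in\mathbb C$, be connections on a $G$-bundle, logarithmic along $D$, with trivial monodromy and residues in fixed conjugacy classes. Choose a holomorphic frame on a disc off $D$ and a rational grading of $\mathfrak g$. Suppose that the matrix of $\nabla$ has only components of degree $\ge-1$. Let $N$ be its component of degree $-1$, and let $\phi_0,\psi_0$ be the lowest components of $\phi,\psi$. Then $N+t\phi_0+t'\psi_0$ is nilpotent on the disc for all $t,t'$.*

**Proof.** Consider the fundamental solution in the adjoint representation, normalized at a point $z_0$ of the disc. It is entire in $(t,t')$ and rational in $z$, with poles of bounded order along $D$. Its Taylor coefficients of degree $k$ in $(t,t')$ are $k$-fold iterated integrals, so they vanish to order $k$ at $z_0$. They are therefore zero for large $k$, and the solution is polynomial in $(t,t')$.

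Let $a,b$ be the degrees of $\phi_0,\psi_0$. Replace $(t,t')$ by $(tu^{a+1},t'u^{b+1})$, and apply the automorphism which multiplies degree $j$ by $u^{-j}$. The connection becomes $d+u(\Lambda+o(1))$ as $u\to+\infty$, where $\Lambda=N+t\phi_0+t'\psi_0$.

Suppose that $\Lambda(z_0)$ has a nonzero eigenvalue. Along a short segment in a suitable direction, transport preserves and expands a cone around the dominant generalized eigenspaces. The solution then grows exponentially with $u$, a contradiction. ∎

We shall often use that a sum of nonzero root vectors, whose roots form an extended Dynkin diagram, is not nilpotent ([Ko1]).

### 3.2 Two flows

Let $\theta$ be the highest root, $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$ its grading, and $E$ the bundle of type $\theta$. Thus ${\rm ad}\,E=\bigoplus\mathfrak g_j\otimes\mathcal O(j)$. The space $H^0({\rm ad}\,E\otimes K)$ is spanned by one form $\phi$, with values in $\mathfrak g_2$. A logarithmic connection on $E$ has no component in $\mathfrak g_{-2}$, and its component in $\mathfrak g_{-1}$ is a constant $\vartheta$.

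We recall the orbits of $Z_G(\theta)$ on $\mathfrak g_{-1}$ (see [Ro]). The open orbit contains $e_\alpha+e_\beta$, where $\alpha+\beta=-\theta$. Its complement is an irreducible quartic $q=0$. A sum of root vectors for three orthogonal roots has a dense orbit in this quartic. Its centralizer in $\mathfrak g_1$ is therefore the line spanned by the gradient of $q$.

**Proposition 3.** *Suppose that $E_x\simeq E$.*

1. *All connections $\nabla+t\phi$ have trivial monodromy, and $q(\vartheta)=0$.*
2. *Suppose that $n={\rm grad}\,q(\vartheta)\in\mathfrak g_1$ is a root vector. Then ${\rm ad}\,E\otimes K(p_1)$ has a section $\psi$ with residue $[n,R_1]$. All connections $\nabla+t\phi+t'\psi$ have trivial monodromy and residues conjugate to the $R_i$.*

**Proof.** A small deformation of $E$ is trivial or isomorphic to $E$. So $E_x\simeq E$ on an open subset of $X$. Let $\mathcal T$ be the set of connections on $E$ obtained from points $x$ of this subset and isomorphisms $E_x\simeq E$.

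Move the three flags by arbitrary $\xi_i\in\mathfrak g$. A first order isomorphism of the bundles is a $\mathfrak g$-valued rational function $\chi$, regular off $D$, such that $\chi_i=\chi-\xi_i$ is a section of ${\rm ad}\,E$ near $p_i$. The connection varies by $d\chi$, and $R_1$ varies by $[R_1,\chi_1(p_1)]$. As $d\chi=0$ only for constant $\chi$, the set $\mathcal T$ is an immersed manifold whose tangent vectors are the forms $d\chi$.

For a $\mathfrak g$-valued form $\eta$ with poles in $D$, the residue theorem gives
$$\sum_i\langle\xi_i,{\rm Res}_{p_i}\eta\rangle=-\sum_i{\rm Res}_{p_i}\langle\chi_i,\eta\rangle.\tag{1}$$
On the left, the residues are taken in the flat trivialization.

For $\eta=\phi$ the right side vanishes, so $\phi=df$ with $f$ rational. Integrating term by term at $p_i$ shows that $f$ differs by a constant from a local section of ${\rm ad}\,E$. So the constant vector field $\phi$ is tangent to $\mathcal T$. The monodromy of $\nabla+t\phi$ is then trivial for small $t$, hence for all $t$. By Lemma 1, $\vartheta+e_\theta$ is nilpotent. The roots $\alpha,\beta,\theta$ form the diagram $\tilde A_2$, so $\vartheta$ is not in the open orbit. Thus $q(\vartheta)=0$ on all of $\mathcal T$.

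It follows that $n={\rm grad}\,q(\vartheta)$ commutes with $\vartheta$ at every point of $\mathcal T$. Hence $[n,R_1]\in\mathfrak g_1\oplus\mathfrak g_2$, and $\psi$ exists. For $\eta=\psi$, the right side of (1) is $\pm\langle n,[R_1,\chi_1(p_1)]\rangle$. This is the variation of $q(\vartheta)$, which is zero. So $\psi$ is exact. Near $p_1$ it differs from a regular form by the derivative of a local section of ${\rm ad}\,E$. As before, $\psi$ is tangent to $\mathcal T$.

The flow of $\psi$ fixes $\vartheta,R_2,R_3$ and moves $R_1$ to $\exp(t'\,{\rm ad}\,n)R_1$. If $n$ is a root vector, then $[n,[n,R_1]]$ is a multiple of $\langle n,R_1\rangle n=0$. The flow is then linear, up to multiples of $\phi$. ∎

## 4. Stabilizers of order three or four

### 4.1 Bundles in type $A$

Let $V$ be a vector space with three general $\mathbb Z$-filtrations, the third having distinct weights. The degree of a subspace is the sum of its induced weights. Assume that $V$ is stable of degree $k$, where either $k=1$, or $k=2$ and $\dim V=6$. Let $\mathcal V$ be the vector bundle of Section 1.1.

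**Lemma 2.** *We have $\mathcal V=F\oplus\mathcal O^{\dim V-k}$ with $F=\mathcal O(1)^k$, and the fibers $F_z$, $z\notin D$, span $V$. If $k=1$, then $F_{p_i}$ has a nonzero projection on every eigenspace of $R_i$. If $k=2$, no fixed plane of $V$ meets all the $F_z$ nontrivially.*

**Proof.** Refine the filtrations to general complete flags. Lowering one weight by $1$ replaces $\mathcal V$ by the subsheaf on which one eigen-coordinate vanishes at $p_i$. If the result is semistable of degree $0$, it is a trivial bundle by [KT] and Proposition 1.

Let $k=1$. Proper subspaces have degree $\le0$. So we obtain a trivial bundle by lowering the last weight of any block of equal weights. This gives the splitting and the assertion on eigenspaces.

Let $k=2$, and lower the $j$-th weight at $p_3$. All degrees are now $\le1$. The degree is supermodular, so there is a smallest subspace $S_0$ of degree $1$. By the stability of $V$, we have $\dim S_0\ge4$. Let $l\neq j$ be a jump of $S_0$ in the third flag. Lowering the $l$-th weight makes all degrees $\le0$. This gives the splitting. It also shows that, for each $j$, at least three of the Plücker coordinates $\Delta_{jl}$ of $F_{p_3}$ are nonzero.

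Finally, a subspace of $V$ defines a subbundle of $\mathcal V$ whose fiber at $p_3$ is a coordinate subspace. The remaining assertions follow. ∎

Now let $k=2$, and let primes denote derivatives in $z$. At a general point, one of the following holds.

- **(a)** $F=\langle v,v'\rangle$.
- **(b)** $F=\langle v,f\rangle$, and $v,v',v'',f,f',f''$ is a basis.
- **(c)** $F=\langle v,f\rangle$, the vectors $v,v',f,f',f'',f'''$ form a basis, and $v''\equiv af'$ modulo $\langle v,v',f\rangle$, with $a\neq0$.
- **(d)** $F=\langle v,v''+cv'\rangle$.

Indeed, if $F+F'$ has rank $3$ we are in case (a), since $F$ contains no fixed line. Otherwise the successive ranks are $(2,4,6)$, which is (b), or $(2,4,5,6)$. In the latter case some $v\in F$ satisfies $v''\equiv af'+bf$ modulo $\langle v,v'\rangle$. Lemma 2 excludes $a=b=0$, and $a=0$ gives (d). In cases (a) and (d), the vectors $v_j=v^{(j-1)}$, $1\le j\le6$, form a basis.

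In case (d), let $V_j\subset\mathcal V$ be the subbundle spanned by $v_1,\dots,v_j$. The map $F\to(\mathcal V/F)\otimes K(D)$ induced by $\nabla$ is a constant matrix of rank $2$. So $V_4=F\oplus\mathcal O^2$, and its fiber at $p_i$ is $F+R_iF$. The next map
$$A:V_4/F\to(\mathcal V/V_4)\otimes K(D)$$
is a $2\times2$ matrix of linear forms, of rank one. Its kernel is spanned by $v_2$ and its image by $v_5$. At least one of these two lines is constant.

**Lemma 3.** *In case (d), suppose that $\ker A$ is constant. Then $R_1$ or $R_2$ has exactly two eigenvalues, both of multiplicity $3$.*

**Proof.** Here $v$ may be taken in $H^0(\mathcal V(-1))$. The quotients $V_j/V_{j-1}$ have degrees $1,0,1,0$ for $j\le4$, and degree $\le0$ for $j=5$. So the maps
$$\nabla_j:V_j/V_{j-1}\to(V_{j+1}/V_j)\otimes K(D),\qquad j=1,2,3,4,$$
have $0$, $2$, $0$ and at most $1$ zeros.

At $p_i$, choose a basis of $V$ adapted to the filtration, with weights $a_j$, in which the coordinates of $v$ have distinct orders $m_j$. Put $o_j=m_j+a_j\ge0$, and number the basis so that the $o_j$ increase. By Vandermonde's formula, $\nabla_j$ vanishes at $p_i$ to order $o_{j+1}-o_j$. Among all local sections, those with these invariants have codimension $\sum_lc_l$, where
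$$c_l=o_l-\#\{j:\ m_l-(o_l-o_j)\le m_j<m_l\}\ \ge0.$$

A section spanning $V$ embeds $V^*$ in a fixed complete linear series on $\mathbb P^1$. Fixing the local invariants at a point defines a bundle over a Schubert cell of the osculating flag. Such cells at distinct points intersect in the expected dimension ([EH]). Since $\chi(\mathcal V(-1))=2$ and $v$ exists for general flags, the codimensions of all the local conditions on $v$ add up to at most $1$.

A zero of $\nabla_2$ off $D$ has codimension at least $4-1=3$, the point being free.

A double zero at $p_i$ gives $(o_1,\dots,o_4)=(0,0,2,2)$ and $o_5\le3$. If $c_3+c_4\le1$, then $\{m_1,m_2\}=\{m,m+1\}$ and $\{m_3,m_4\}=\{m+2,m+3\}$ for some $m$. Then $c_5=0$ would force $m_5=m+o_5$, a repeated order. So a double zero has codimension at least $2$.

Hence $\nabla_2$ vanishes at two of the $p_i$. At such a point $v$ lies in a sum of two eigenspaces of $R_i$. This has codimension at least $6-e-e'$, where $e,e'$ are the two largest multiplicities. So the two points are $p_1$ and $p_2$, one with $e+e'=6$ and the other with $e+e'\ge5$.

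The three flag varieties then have dimensions at most $9$, $11$ and $15$. By stability these add up to at least $35$. So the first is ${\rm Gr}(3,6)$. ∎

### 4.2 Exclusion of these stabilizers

**Proposition 4.** *The stabilizer of every semistable point has order at most $2$.*

**Proof.** Otherwise, take $X_H$ with $m\ge3$ as in Proposition 2, and a general $x\in X_H$. Let $U\subset\mathfrak g$ be the sum of the root spaces in the class of $X_H$. It is a minuscule $H$-module. It is the tensor product of three standard modules, except for $H=A_5A_2$, where $U=\Lambda^2V\otimes W$ with $\dim V=6$ and $\dim W=3$.

After a shift of the weights by scalars, Lemma 2 applies to each factor. So the type of $E_x$ is the highest weight of $U$, which is a root. Hence Proposition 3 applies, and $\phi$ spans the tensor product of the lines $\det F$.

In a factor with $k=1$, use the frame formed by the derivatives of a generator of $F$, with degrees decreasing by one at each step. For three standard factors, and in case (a), the roots of $N+\phi_0$ form the extended Dynkin diagram of $G$. In case (b) they form $\tilde E_6$. Both contradict Lemma 1.

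It remains to treat (c) and (d). Let $w_1,w_2,w_3$ be the frame of $W$. We omit the sign $\wedge$.

*Case (c).* Put $g=v'-af$. Give the frame $v,g,f,f',f'',f'''$ the degrees $1,0,0,-1,-2,-3$. Then $Nv=g+af$, $Ng=0$, $Nf=f'$, and $\phi_0=vf\otimes w_1$.

The lowering simple roots of our frames and the weight of $vg\otimes w_1$ form $\tilde E_7$. Its branch node corresponds to ${\rm SL}\langle g,f\rangle$. Give this node degree $0$ and the others degree $1$. This defines a $\mathbb Z/14$-grading of $\mathfrak g$ whose degree zero group is $T\cdot{\rm SL}_2$, and $N+\phi_0$ has degree $1$.

The components of $N+\phi_0$ at the three neighbors of the branch node are the vectors $y_1=g+af$, $y_2=f$ and $y_3=g$ of $\mathbb C^2$. Its four other components are nonzero. Multiply $\det(y_1,y_2)\det(y_1,y_3)\det(y_2,y_3)^2$ by these four coordinates, each raised to its mark. The result is an invariant of $T\cdot{\rm SL}_2$ which does not vanish at $N+\phi_0$. So $N+\phi_0$ is not nilpotent ([Vi]), against Lemma 1.

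*Case (d).* Here $Nv_j=v_{j+1}$, $Nw_j=w_{j+1}$ and $\phi_0=v_1v_3\otimes w_1$. The element $\vartheta$ is a sum of three orthogonal root vectors. It commutes with the root vector
$$n=v_1v_2v_3v_4\otimes w_1w_2\in U^*\cap\mathfrak g_1.$$
So Proposition 3 provides a form $\psi$. It is the constant section of the trivial bundle $(U^*\cap\mathfrak g_1)\otimes\mathcal O(1)\otimes K(p_1)$ with value $[n,R_1]$.

If $\ker A$ is not constant, then $A(p_1)$ maps $v_2$ to a nonzero multiple of $v_5$ at a general point. Up to a scalar,
$$\psi_0=v_1v_3v_4v_5\otimes w_1w_2.\tag{2}$$

If $\ker A$ is constant, we may assume that Lemma 3 applies to $R_1$. Then $R_1$ preserves $V_4$, and its traceless part has trace zero on $V_4$. So $R_1$ acts on $n$ through the factor $w_1w_2$ only.

Suppose that $R_1$ preserves the plane $\langle w_1,w_2\rangle$. By Lemma 2 and stability, its eigenvalues on $W$ are $y,y,-2y$ with $y\ne0$, and its trace on the plane is $-y$. Then $\psi$ is a nonzero multiple of $n$, and the roots of $N+\psi_0$ form $\tilde E_7$. This contradicts Lemma 1. Hence, up to a scalar,
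$$\psi_0=v_1v_2v_3v_4\otimes w_1w_3.\tag{3}$$

By Lemma 1, $N+t\phi_0+t'\psi_0$ is always nilpotent. Put $e=v_1v_2\otimes w_1$ and $e'=v_1v_2\otimes w_2$. Then $[N,e]=\phi_0+e'$, and $e$ commutes with $\phi_0$, $e'$ and $\psi_0$. Conjugating by $\exp(te)$ shows that $N-te'+t'\psi_0$ is always nilpotent.

Let $N'$ be $N$ without its term $w_1\mapsto w_2$. Conjugate by ${\rm diag}(u^2,u^{-1},u^{-1})\in{\rm SL}(W)$, rescale $t$ and $t'$, and pass to the limit. We find that $N'+e'+t'\psi_0$ is nilpotent for all $t'$.

The roots of $N'+e'$ form the diagram $E_7$, so this element is regular nilpotent. Its centralizer is spanned by the differentials of the invariant polynomials ([Ko2]). Hence $\psi_0$ is orthogonal to this centralizer.

Let $b=2v_2v_6-v_3v_5$ in case (2), and $b=v_4v_6$ in case (3). Then $N^2b=0$, so
$$\kappa=b\otimes w_3-Nb\otimes w_2$$
commutes with $N'$. Let $\kappa'$ be $v_1v_2v_3v_4\otimes w_2w_3$ in case (2), and $v_1v_2v_3v_6\otimes w_2w_3$ in case (3).

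The bracket $U\times U\to U^*$ is the wedge product. So $[e',\kappa]$ is a multiple of $[N',\kappa']$, and $[e',\kappa']=0$. Hence $\kappa+c\kappa'$ centralizes $N'+e'$ for some $c$. But $\langle\psi_0,\kappa'\rangle=0$ and $\langle\psi_0,\kappa\rangle\neq0$. This contradiction proves the proposition. ∎

## 5. Broken lines

### 5.1 Definition and exchanges

Put $\lambda=\lambda_1$, $\nu=\lambda_2^*$ and $\mu=\lambda_3$.

**Definition.** A *broken line* is a piecewise linear path $\pi:[0,1]\to\mathbb R\Phi$, together with times $0\le t_1\le\dots\le t_n\le1$ and roots $\beta_1,\dots,\beta_n$, its *folds*. Its successive velocities $\sigma_0,\dots,\sigma_n$ are Weyl conjugates of $\mu$, and we require
$$\sigma_a=s_{\beta_a}\sigma_{a-1}=\sigma_{a-1}+k_a\beta_a,\qquad k_a>0,\qquad h_a:=\langle\pi(t_a),\beta_a\rangle\ge0.$$
The line goes *from $\lambda$ to $\nu$* if its endpoints are Weyl conjugate to these weights. Its *coefficients* are the numbers $n_a=t_ak_a$.

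Between $t_a$ and $t_{a+1}$ we have
$$\pi(t)=\pi(0)+t\sigma_a-\sum_{b\le a}n_b\beta_b.\tag{4}$$
So $\sum n_a\beta_a\in Q$ for a line from $\lambda$ to $\nu$. The LS paths in Littelmann's tensor product rule [Li] are broken lines.

A fold is *degenerate* if $t_a\in\{0,1\}$ or $h_a=0$. Degenerate folds can be deleted; when $h_a=0$, one applies $s_{\beta_a}$ to the rest of the line. The other coefficients do not change. If $\pi(0)$ is a weight, (4) shows that the deleted coefficient is an integer plus an integral combination of the others.

Two consecutive nondegenerate folds $\beta,\beta'$ at the same time can be *exchanged* without changing the path:

| $\langle\beta,\beta'\rangle$ | condition | new roots | new $k$'s |
|---|---|---|---|
| $0$ | | $\beta',\ \beta$ | $k',\ k$ |
| $-1$ | $k>k'$ | $\beta+\beta',\ \beta$ | $k',\ k-k'$ |
| $-1$ | $k<k'$ | $\beta',\ \beta+\beta'$ | $k'-k,\ k$ |
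| $1$ | $h\le h'$ | $\beta'-\beta,\ \beta$ | $k',\ k+k'$ |
| $1$ | $h>h'$ | $\beta',\ \beta-\beta'$ | $k+k',\ k$ |

When $\langle\beta,\beta'\rangle=-1$ we have $k\ne k'$, because $\mu$ is regular. The coefficients undergo the same unimodular substitution as the $k$'s. Applied to nearby coefficients, this substitution reverses the sign of the difference of the two times. So an exchange continues a family of lines past a collision.

We shall also use the functional $\Psi(\pi)=\int_0^1|\pi|^2$. Deletions and exchanges do not change it. If the coefficients vary linearly, then
$$\dot\Psi=-2\sum_a\dot n_a\Big\langle\beta_a,\int_{t_a}^1\pi\Big\rangle,\qquad \ddot\Psi=2\int_0^1|\dot\pi|^2+2\sum_a\dot t_a^{\,2}k_ah_a.\tag{5}$$
For a nontrivial variation of a nondegenerate line, $\ddot\Psi>0$.

### 5.2 Tight lines

Let $\pi$ have no degenerate fold. Let $C_0$ and $C_1$ be the Weyl chambers containing $\pi(t)$ for $t$ near $0$ and near $1$. Write $\ell(\cdot,\cdot)$ for the number of separating root hyperplanes, and set
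$$d(\pi)=\ell(C_0,\sigma_0)-\ell(C_1,\sigma_n)-\ell(C_0,C_1).$$

Perturb $\pi$ on $[\epsilon,1-\epsilon]$, so that its folds occur at distinct regular points and it crosses walls one at a time. Its projection to the dominant chamber has velocities which decrease in the Bruhat order. Their length drops by $1$ at a wall crossing. At a fold $\beta$ it drops by $1+2\delta$, where $\delta$ is the number of *splittings* of the fold. A splitting is a decomposition $\beta=\gamma+\gamma'$ into two roots which are positive at the fold point and negative on the incoming velocity.

Hence $n\le d(\pi)\le|\Phi^+|$. We call $\pi$ *tight* if $n=d(\pi)$. This means that the perturbed line has no splitting and crosses no wall twice.

**Lemma 4.** *Let $\pi$ be a broken line from $\lambda$ to $\nu$.*

1. *Its roots generate a sublattice of $Q$ of index at most $2$.*
2. *If $\pi$ is tight, or a limit of tight lines, then its coefficients are not all integers.*

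**Proof.** (1) Let $H\supset T$ be the subgroup whose roots are those in the sublattice. We may assume that the times are rational and no fold is degenerate. Project $\pi$ to the dominant chamber of $H$. After a dilation, the result is an LS path for $H$. So some $X_H$ meets $X^{\rm ss}(L)$. The center ${\rm Hom}(Q/Q_H,\mathbb C^*)$ of $H$ fixes $X_H$, and Proposition 4 applies.

(2) The dominant projection of $\pi$ comes with a saturated Bruhat chain, obtained as a limit from the perturbed lines. Suppose that the coefficients are integers. For a step with root $\gamma$, at time $t$ and with velocity $\sigma$, the number $t\langle\sigma,\gamma\rangle$ is then an integer. At a fold it is $\pm n_a$, and at a wall crossing this follows from (4). So the projection is a dominant LS path from $\lambda$ to $\nu$. By [Li], $\Gamma(X,L)^G\ne0$, a contradiction. ∎

**Lemma 5.** *There is a tight line from $\lambda$ to $\nu$ with exactly $r$ folds.*

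**Proof.** Stable points exist, and the Mumford function of a point is continuous in the weights ([Re]). So broken lines from $\lambda$ to $\nu'$ exist for all rational dominant $\nu'$ near $\nu$. Take $\nu'$ general. Among the lines which maximize $\Psi$, choose one with the fewest folds. It stays nondegenerate under all exchanges.

Group its folds by their times $\tau_j$, and let $\Delta_j$ be the total jump of the velocity at $\tau_j$. The $\Delta_j$ span $\mathbb R\Phi$, since $\nu'$ is general. They are independent, since a relation would give a two-sided variation with $\ddot\Psi>0$. So there is a $\zeta$ such that $y(t)=\zeta+\int_t^1\pi$ satisfies $\langle\Delta_j,y(\tau_j)\rangle=0$ for all $j$.

Any small variation can be corrected, by moving the $\tau_j$, so that it fixes the endpoint. Its first derivative is then $-2\sum\dot n_a\langle\beta_a,y(t_a)\rangle$.

Fix a time $\tau_j$ and put $y=y(\tau_j)$. Moving an initial part of its group of folds earlier must give $\dot\Psi<0$. Therefore:

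$(*)$ On every intermediate velocity of the group, $\langle\cdot,y\rangle$ is smaller than its common value on the incoming and outgoing velocities.

Suppose that the group has several folds. Among its exchanged versions, take one which maximizes $\sum\langle\sigma_a,y\rangle$. Let $\sigma_a$ be the first velocity at which $\langle\cdot,y\rangle$ is minimal. Then $\langle\beta_a,y\rangle<0\le\langle\beta_{a+1},y\rangle$. In each row of the table, the exchange increases $\langle\sigma_a,y\rangle$, a contradiction. So there are exactly $r$ folds. They lie at regular points, since $\nu'$ is general.

If $\beta=\gamma+\gamma'$ is a splitting, the fold $\beta$ can be replaced by $(\gamma,\beta,\gamma')$ or by $(\gamma',\beta,\gamma)$. Then $(*)$ gives $\langle\gamma,y\rangle<0$ and $\langle\gamma',y\rangle<0$, whereas $\langle\beta,y\rangle=0$. So there is no splitting.

Suppose that a root $u$ vanishes on $\pi$ at interior times $t'<t''$ and is negative between them. Insert a degenerate fold $u$ at $t'$, reflecting the rest of the line, and raise its level $h$. Maximality gives $\langle u,y(t')\rangle\ge0$. The same operation with $-u$ at $t''$ gives $\langle u,y(t'')\rangle\le0$. But $\langle u,y(t'')-y(t')\rangle=-\int_{t'}^{t''}\langle u,\pi\rangle>0$. So no wall is crossed twice.

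Now let $\nu'\to\nu$. The limit line has no degenerate fold, by Lemma 4(1), and it is tight. ∎

### 5.3 Adding a fold

Fix $\pi$ as in Lemma 5. By Lemma 4, its roots generate a lattice $Q_H$ of index exactly $2$. Call a root *odd* if it is not in $Q_H$. Consider the sets of roots
$$I_0=\{u:\langle\pi(0),u\rangle>0,\ \langle\sigma_0,u\rangle>0\},\qquad I_1=\{u:\langle\pi(1),u\rangle>0>\langle\sigma_n,u\rangle\},$$
$$I_2=\{u:\ u>0\text{ on }C_0,\ u<0\text{ on }C_1\}.$$
For any nondegenerate line from $\lambda$ to $\nu$, the sum $d(\pi)+|I_0|+|I_1|+|I_2|$ depends only on $\lambda$ and $\nu$.

**Lemma 6.** *One of the sets $I_0,I_1,I_2$ contains an odd root.*

**Proof.** Let $\omega$ be the number of odd roots. Let $\omega_0$ and $\omega_1$ be the numbers of those orthogonal to $\pi(0)$ and to $\pi(1)$.

Along the perturbed line, count the odd hyperplanes separating position and velocity. This number drops by one at each odd crossing. It does not change at an even fold without splitting. It follows that the three sets contain $(\omega-\omega_0-\omega_1)/2$ odd roots in total.

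We must show that $\omega_0+\omega_1<\omega$. The variety $X_H$ found in Lemma 4 has stable points. So for each simple factor of $H$, the dimensions of its three flag varieties add up to at least the dimension of that factor.

Let $H=H'A_1$, with $H'=A_5$ or $D_6$. The odd roots come in pairs $\varpi\pm\alpha/2$, where $\alpha$ is the root of $A_1$. By stability, $\alpha$ is nonzero on both endpoints, so $\omega_i\le\omega/2$. If equality holds, the endpoint takes only two values on the weights $\varpi$. Its flag variety for $H'$ is then cominuscule. This cannot happen for both endpoints, since $9+9+15<35$ and $15+15+30<66$.

Let $H=A_7$, so that $\omega=70$. Let $e_0,e_1$ be the dimensions of the centralizers of the endpoints in $H$. The dimension inequality gives $e_0+e_1\le56$. The centralizer of an endpoint in $\mathfrak g$ is a Levi subalgebra with nonzero center. An involution of a semisimple Lie algebra has trace at least minus the rank. So $\omega_i\le e_i+5$, and $\omega_0+\omega_1\le66$. ∎

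**Lemma 7.** *There is a tight line from $\lambda$ to $\nu$ with $r+1$ folds, whose roots generate $Q$ and whose coefficients are not all in $\frac12\mathbb Z$.*

**Proof.** All exchanged versions of $\pi$ are nondegenerate, by Lemma 4(1). For each of them, small changes of the times move the endpoint in a polyhedral cone of full dimension. Across each facet of this cone lies the cone of another version. So these cones cover $\mathbb R\Phi$. In particular, for any root $u$ and small $h>0$, there is a line $\pi_h$ near $\pi$, with $r$ folds generating $Q_H$, which goes from $\pi(0)$ to $\pi(1)+hu$.

Suppose that $I_2$ contains an odd root. Choose one, $u$, of minimal height relative to $C_0$. It is not a sum of two elements of $I_2$, so $\ell(C_0,s_uC_1)=\ell(C_0,C_1)-1$. The line $\pi_h$ crosses the hyperplane $\langle u,\cdot\rangle=h$ downwards. Reflect the part after this crossing in that hyperplane. The new line ends at $s_u\pi(1)$. It has the same $|I_0|$ and $|I_1|$, and $|I_2|$ is smaller by one. So it is tight.

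Otherwise, reversing time if necessary, we may assume that $I_0$ contains an odd root. Choose one, $u$, with $\langle\sigma_0,u\rangle$ minimal. Start from $\pi(0)$ with velocity $s_u\sigma_0$, fold along $u$ with coefficient $h$, and then follow $\pi_h-hu$. The root $u$ leaves $I_0$.

The other changes come from the pairs $\gamma+\gamma'=u$ of roots positive on $\sigma_0$. In such a pair we may assume that $\gamma\in I_0$, and $\gamma$ leaves $I_0$. One of $\gamma,\gamma'$ is odd, so our choices imply $\gamma'\notin I_0\cup I_2$. If $\langle\pi(0),\gamma'\rangle<0$, then $-\gamma'$ enters $I_0$. If $\langle\pi(0),\gamma'\rangle=0$, then $-\gamma'$ enters $I_2$. So $|I_0|+|I_1|+|I_2|$ drops by exactly one, and the new line is tight.

In both cases the roots generate $Q$. The coefficients of $\pi$ lie in $\frac12\mathbb Z$ and have moved by a small nonzero amount. ∎

### 5.4 Proof of the theorem

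Take the line of Lemma 7. Its roots generate $Q$, so its vector of coefficients is $n^0+\rho c$, where $n^0$ is integral and $c$ is a primitive integral relation between the roots. We have $\rho\notin\frac12\mathbb Z$. Changing $n^0$ and the sign of $c$, we may assume that $-\frac12<\rho<0$.

Perturb the times so that they are distinct and the endpoint is general. Then move the coefficients in the direction $c$. This fixes both endpoints and the first and last velocities. When two times meet, perform the exchange, transform $n^0$ and $c$ by its substitution, and continue. Stop when a fold becomes degenerate.

Two coincidences of times never occur together, since a line with at most $r-1$ distinct times has a special endpoint. By (5), $\dot\Psi$ is continuous across exchanges and strictly increasing. So no sequence of roots recurs with the same $c$. The process therefore stops after a bounded number of exchanges.

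Let the perturbation tend to zero, along a subsequence with a fixed sequence of exchanges. We obtain a continuous family of lines from $\lambda$ to $\nu$, along which $\rho$ does not decrease. Its last member has a degenerate fold.

Deleting a degenerate fold from a member of the family leaves $r$ folds. By Lemma 4(1), all coefficients of that member lie in $\frac12\mathbb Z$, and so $\rho\in\frac12\mathbb Z$. Hence the family reaches $\rho=0$, and its members with $\rho<0$ are nondegenerate.

These members have the same endpoints, end velocities and number of folds as the line of Lemma 7. So they are tight. Their limit at $\rho=0$ has integral coefficients, which contradicts Lemma 4(2). The counterexample fixed in Section 2 does not exist, and the theorem is proved. ∎

**Remark.** The type of $G$ matters only through the list of centralizers in Proposition 2, which is used in Section 4 and Lemma 6. For $E_8$ the main missing step is the analogue of Proposition 4.
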